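# The sharp size of Kakeya sets, and endpoint estimates for the Helmholtz equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** The $\delta$-neighbourhood of every Kakeya set in $\mathbb R^d$ has volume at least $c_d|\log\delta|^{-(d-1)}$. This matches the constructions of Fernández-Delgado–de la Salle and Altaf. We deduce it from the endpoint restriction estimate for the sphere with the optimal power of the logarithm, and we also find the optimal power for Bochner–Riesz annuli. The same argument bounds $L^2$-normalized eigenfunctions on flat $d$-tori in $L^{2d/(d-1)}$, uniformly in the eigenvalue.

## 1. Results

Throughout,
$$d\ge2,\qquad m=d-1,\qquad p=\frac{2d}{d-1}=2+\frac2m,\qquad\langle x\rangle=(1+|x|^2)^{1/2}.$$
A Kakeya set $K\subset\mathbb R^d$ contains a unit segment in every direction, and $K(\delta)$ is its $\delta$-neighbourhood. The maximal function $\mathcal K_\delta g(e)$ is the supremum of the averages of $|g|$ over tubes of length $1$, radius $\delta$ and direction $e$.

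### What was known

In the plane, the least possible size of $|K(\delta)|$ is $\asymp|\log\delta|^{-1}$ (Córdoba [Co], Keich [K]). Fernández-Delgado and de la Salle [FS] and Altaf [A] constructed Kakeya sets with $|K(\delta)|\lesssim|\log\delta|^{-(d-1)}$ in every dimension. This is conjectured in [FS] to be optimal.

Wang and Zahl [WZ] proved the Kakeya conjecture in $\mathbb R^3$. In October 2026, OpenAI [O] announced the local smoothing conjecture in all dimensions, with loss $(\log)^{2/p}$ at the critical exponent. The known example forces only $(\log)^{1/p}$; see the exposition [W]. By the standard implications, [O] gives
$$|K(\delta)|\gtrsim|\log\delta|^{-2(d-1)},$$
as well as Theorem 1(a) and Corollary 3 below with twice our exponents. These are the best previous bounds I know for $d\ge3$.

### What is new

**Theorem 1.** Let $0<\delta<1/2$.

(a) $\|\mathcal K_\delta\|_{L^d(\mathbb R^d)\to L^d(S^{d-1})}\asymp(\log\frac1\delta)^{(d-1)/d}$.

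(b) Every Kakeya set satisfies $|K(\delta)|\ge c_d(\log\frac1\delta)^{-(d-1)}$.

(c) Let $r^d\Psi(\log_2\frac1r)$ be a gauge function with $\Psi$ positive and nondecreasing. Every Kakeya set has positive Hausdorff measure for this gauge if and only if
$$\int^\infty\Psi(s)^{-1/(d-1)}\,ds<\infty .$$

Part (c) also closes the gap left in the plane by Keich, who placed the exact gauge between $r^2\log\frac1r$ and $r^2\log\frac1r\,(\log\log\frac1r)^{2+\varepsilon}$.

Theorem 1 follows from an estimate for solutions of $\Delta w+w=0$. Fix $\psi\in C_c^\infty(\mathbb R^m)$ with $\psi=1$ for $|\kappa|\le1/2$ and $\psi=0$ for $|\kappa|\ge3/4$. Put
$$\omega(\kappa)=\sqrt{1-|\kappa|^2},\qquad \xi(\kappa)=(\kappa,\omega(\kappa)),\qquad U(t)=\psi(D)e^{it\omega(D)} .$$

**Theorem 2.** For $R\ge2$ and $f\in L^p(\mathbb R^m)$,
$$\int_{-R}^R\|U(t)f\|_p^p\,\frac{dt}{1+|t|}\lesssim\log R\;\|f\|_p^p .$$

**Corollary 3.** Let $\mathcal Eg(x)=\int_{S^{d-1}}e^{ix\cdot\xi}g(\xi)\,dS(\xi)$, and fix a nonzero $\Phi\in C_c^\infty(\mathbb R)$. For large $R$ and small $\delta$,
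$$\|\mathcal E\|_{L^p(S^{d-1})\to L^p(B_R)}\asymp(\log R)^{1/p},\qquad 
\Big\|\Phi\Big(\frac{1-|D|}{\delta}\Big)\Big\|_{L^p(\mathbb R^d)\to L^p(\mathbb R^d)}\asymp\Big(\log\frac1\delta\Big)^{1/p}.$$

For exponential sums, the method gives an estimate with no loss at all. Let $\mathrm M$ denote the mean value of an almost periodic function.

**Theorem 4.** If $\varphi(x)=\sum_nc_ne^{i\xi_n\cdot x}$ is a finite sum with distinct $\xi_n\in S^{d-1}$, then
$$\mathrm M(|\varphi|^p)^{1/p}\le C_d\Big(\sum_n|c_n|^2\Big)^{1/2}.$$
In particular, every Laplace eigenfunction on every flat $d$-torus, with normalized measure, satisfies $\|\varphi\|_{2d/(d-1)}\le C_d\|\varphi\|_2$.

For $d=2$ this is Zygmund's $L^4$ inequality [Z]. For $d\ge3$ the question of uniform bounds goes back to Bourgain [Bo], and to my knowledge none was known for any exponent above $2$. Bourgain and Demeter [BD] lose an arbitrarily small power of the eigenvalue, in a larger range of exponents. Temur's square function estimate [Te], deduced from [O], loses $(\log)^{5/p}$.

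### Method and credit

The framework is due to [O], and I follow its description in [Te, §3]. One lifts a wave to a positive, divergence-free quaternionic matrix field. The Monge–Ampère energy of its slices is then almost superharmonic in a three-dimensional time variable. In that construction one stops a wavelength away from the real time axis, and $\|w(t)\|_p^p$ enters as a boundary value on a thin cylinder. This costs a logarithm.

The new ingredient is an explicit field for the Helmholtz equation that is exactly conserved all the way down to the real points, where it is singular. Its energy has a logarithmic pole on the time axis, of strength at least $c\|w(t)\|_p^p$. The norm therefore enters as a *charge*, and that logarithm is not lost. We also replace the Dirichlet problem by a penalized equation on a torus, which is easy to solve.

No result of [O] or [Te] is assumed. We use textbook harmonic analysis, quaternionic linear algebra, and the Evans–Krylov and Schauder theorems [CC]. The construction in [A] is used only for the sharpness assertions in Theorem 1.

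## 2. Quaternionic Hessians

Let $\mathbb H$ be the quaternions. Put $\mathbb C=\mathbb R+\mathbb Ri$ and $\mathbb V=\mathbb R+\mathbb Ri+\mathbb Rj$, the latter with basis $(e_0,e_1,e_2)=(1,i,j)$. We write a column $z\in\mathbb V^n\cong\mathbb R^{3n}$ as
$$z=x+y,\qquad y=i\eta+j\zeta,\qquad x,\eta,\zeta\in\mathbb R^n .$$

We use the following standard facts about Hermitian quaternionic $n\times n$ matrices; see [Al, §1]. They are unitarily diagonalizable with real eigenvalues. The product of the eigenvalues is the Moore determinant, a homogeneous real polynomial of degree $n$. It satisfies $\det(CBC^*)=\det(CC^*)\det B$ and
$$\det\begin{pmatrix}D&c\\c^*&\ell\end{pmatrix}=(\ell-c^*D^{-1}c)\det D.\tag{1}$$
By simultaneous diagonalization, $\det^{1/n}$ is increasing and concave on the positive cone.

Put $\langle A,B\rangle=\operatorname{Re}\operatorname{tr}AB$, so that $\langle A,\xi\xi^*\rangle=\xi^*A\xi$. Every $B\ge0$ is a sum of matrices $\xi\xi^*$. Hence $\langle A,B\rangle\ge0$ when $A,B\ge0$.

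For a real function $u$ and a Hermitian matrix field $A$, define
$$(\mathsf Hu)_{ll'}=\sum_{\alpha,\alpha'}e_\alpha\bar e_{\alpha'}\,\partial_{l\alpha}\partial_{l'\alpha'}u,\qquad
(\operatorname{div}A)_{l'}=\sum_{l,\alpha}\bar e_\alpha\,\partial_{l\alpha}A_{ll'} .$$
Call $A$ *closed* if $\operatorname{div}A=0$. The passage from the real Hessian to $\mathsf H$ sends $\xi\otimes\xi$ to $\xi\xi^*$, so it preserves order. We have $\mathsf H|x|^2=2I$, $\mathsf H|y|^2=4I$, and $\mathsf H\,g(u)=g'\mathsf Hu+g''\nabla u\nabla u^*$. Consequently
$$\mathsf H(-\langle z\rangle^{-1})\ge3\langle z\rangle^{-5}I,\qquad
\mathsf H\log(r^2+|y|^2)=4\,\frac{(r^2+|y|^2)I-yy^*}{(r^2+|y|^2)^2}.\tag{2}$$

If $A$ is closed, the real symmetric matrix $\hat A_{l\alpha,l'\alpha'}=\operatorname{Re}(\bar e_\alpha A_{ll'}e_{\alpha'})$ is divergence-free. Thus
$$\langle A,\mathsf Hu\rangle=\nabla\cdot(\hat A\nabla u),\tag{3}$$
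and this operator is formally self-adjoint.

Let $\det(B_1,\dots,B_n)$ be the symmetric multilinear form associated with $\det$. Define the Hermitian matrix $\mathsf C(B_1,\dots,B_{n-1})$ by
$$\langle\mathsf C(B_1,\dots,B_{n-1}),B\rangle=n\det(B_1,\dots,B_{n-1},B).$$
Then $\operatorname{cof}B=\mathsf C(B,\dots,B)$ is the gradient of $\det$ at $B$.

**Lemma 5.** If all $B_l\ge0$, then $\mathsf C(B_1,\dots,B_{n-1})\ge0$. For smooth $u_l$, the field $\mathsf C(\mathsf Hu_1,\dots,\mathsf Hu_{n-1})$ is closed.

*Proof.* If $\Xi$ has columns $\xi_1,\dots,\xi_n$, then $\det(\sum t_l\xi_l\xi_l^*)=t_1\cdots t_n\det(\Xi\Xi^*)$. So $\det(\xi_1\xi_1^*,\dots,\xi_n\xi_n^*)$ is nonnegative, and it vanishes if two columns agree. This proves positivity. It also shows that $\mathsf C=\mathsf C(\xi_1\xi_1^*,\dots,\xi_{n-1}\xi_{n-1}^*)$ satisfies $\xi_l^*\mathsf C\xi_l=0$, and hence $\xi_l^*\mathsf C=0$, for $l<n$.

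Closedness is a multilinear differential identity with constant coefficients. It suffices to check it on the real exponentials $u_l=e^{\operatorname{Re}\xi_l^*z}$ with $\xi_l\in\mathbb V^n$. For these the divergence is $(\sum\xi_l)^*\mathsf C\prod u_l=0$. ∎

On $\mathbb V^d$ write $z=(z',q)$, where $z'=x'+y'\in\mathbb V^m$ and $q=t+\tau$, with $t=x_d$ and $\tau=y_d$. Let $\mathbb T$ be a quotient of $\mathbb V^m$ by a full lattice, and let $A$ be closed on $\mathbb T\times\Omega$ with $\Omega\subset\mathbb V$ open. Since $\hat A_{d\alpha,d\alpha'}=A_{dd}\delta_{\alpha\alpha'}$,
$$\partial_{q_\alpha}A_{dd}=-\sum_{l<d,\ \alpha'}\partial_{l\alpha'}\hat A_{l\alpha',d\alpha}.\tag{4}$$
Integration by parts gives $\int_{\mathbb T}(\hat A\nabla u)_{d\alpha}=\partial_{q_\alpha}\int_{\mathbb T}uA_{dd}$. With (3), this yields
$$\Delta_q\int_{\mathbb T}u\,A_{dd}\,dz'=\int_{\mathbb T}\langle A,\mathsf Hu\rangle\,dz' .\tag{5}$$

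## 3. An almost superharmonic energy

Fix $\lambda,\beta>0$, and let $\mathsf H'$ be the Hessian in $z'$. For a smooth $\mu\ge0$ on $\mathbb T$, consider
$$D:=\lambda I+\mathsf H'u>0,\qquad\det D=\mu+\lambda^me^{\beta u}.\tag{6}$$
A *subsolution* is a smooth function satisfying (6) with $\ge$ in place of $=$. Call $\mu$ *admissible* if it has a subsolution.

**Lemma 6.** If $\mu$ is admissible, then (6) has a unique smooth solution $u[\mu]$. It depends smoothly on parameters, and $\underline u\le u[\mu]\le0$ for every subsolution $\underline u$.

*Proof.* At a maximum of $u$ we have $\det D\le\lambda^m$, so $u\le0$. Comparing determinants at a maximum of $\underline u-u$ gives $\underline u\le u$, and hence uniqueness.

Apply the continuity method to $\theta\mu$, $0\le\theta\le1$, starting from $u=0$. The linearization $\langle\operatorname{cof}D,\mathsf H'\,\cdot\,\rangle-\beta\lambda^me^{\beta u}$ is elliptic and invertible. This gives openness and smooth dependence.

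For closedness, we already have $\underline u\le u\le0$. Write the equation as
$$(\det D)^{1/m}=G(z',u):=(\theta\mu+\lambda^me^{\beta u})^{1/m}.$$
The function $G$ is log-convex in $u$ and has $G_u>0$. So $G_u,G_{uu}\ge c>0$ on the relevant compact range. Differentiate twice in a unit direction $e$. By concavity, at a maximum of $u_{ee}$,
$$0\ge G_{ee}+2G_{eu}u_e+G_{uu}u_e^2+G_uu_{ee}\ge-C+G_uu_{ee}.$$
Thus $u_{ee}\le C$. Since $\Delta u>-m\lambda$, all second derivatives are bounded. Also $\det D\ge c$, so $D$ stays in a compact subset of the open positive cone. There the equation is concave and uniformly elliptic, and the Evans–Krylov and Schauder estimates finish the proof. The constants in this paragraph are not used again. ∎

For admissible $\mu$, define
$$F(\mu)=\int_0^1\!\!\int_{\mathbb T}(-u[\theta\mu])\,\mu\,dz'\,d\theta .\tag{7}$$
By Lemma 6, $0\le F(\mu)\le\int(-u[\mu])\mu$.

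**Lemma 7.** Let $A\ge0$ be smooth and closed on $\mathbb T\times\Omega$. Suppose each $\mu_q=A_{dd}(\cdot,q)$ is admissible. Then
$$\Delta_qF(\mu_q)\le\lambda\int_{\mathbb T}\operatorname{tr}A\,dz' .$$

*Proof.* Put $E(u)=\int_0^1\int_{\mathbb T}u\det D_\theta\,dz'd\theta$, where $D_\theta=\lambda I+\theta\mathsf H'u$. By Lemma 5 and self-adjointness, its first variation is
$$\int_{\mathbb T}\dot u\int_0^1(\det D_\theta+\theta\,\partial_\theta\det D_\theta)\,d\theta=\int_{\mathbb T}\dot u\det D .$$
It follows that, with $u=u[\mu]$,
$$F(\mu)=E(u)-\int u\mu-\frac{\lambda^m}{\beta}\int(e^{\beta u}-1).\tag{8}$$
Indeed, along the path $\theta\mu$ the right side starts at $0$, and by (6) its derivative is $-\int u[\theta\mu]\,\mu$.

Now let $u(z',q)=u[\mu_q](z')$ and $I'=\operatorname{diag}(1,\dots,1,0)$. Write
$$H=\lambda I'+\mathsf Hu=\begin{pmatrix}D&c\\c^*&\ell\end{pmatrix},\qquad \ell=\Delta_qu,\qquad S=\ell-c^*D^{-1}c\le\ell .$$
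The field $\operatorname{cof}(\lambda I'+\theta\mathsf Hu)$ is closed by Lemma 5. Its last diagonal entry is $\det D_\theta$, by (1). Applying (5) to it gives
$$\Delta_qE(u)=\int_{\mathbb T}\int_0^1\partial_\theta\det(\lambda I'+\theta\mathsf Hu)\,d\theta=\int_{\mathbb T}\det H=\int_{\mathbb T}(\mu_q+\lambda^me^{\beta u})S .$$
Since $H\ge\operatorname{diag}(0,\dots,0,S)$ and $A\ge0$, formula (5) also gives
$$\Delta_q\int u\mu_q=\int\langle A,H-\lambda I'\rangle\ge\int\mu_qS-\lambda\int\operatorname{tr}A .$$
Finally, $\beta^{-1}\Delta_qe^{\beta u}\ge e^{\beta u}\ell\ge e^{\beta u}S$. Insert these three relations into (8). ∎

## 4. The field of a Helmholtz wave

Let $w$ be entire on $\mathbb C^d$ with $\sum_l\partial_l^2w=-w$. At $z=x+i\eta+j\zeta\in\mathbb V^d$ with $y\ne0$, put
$$W=w(x+i\eta),\qquad W_l=(\partial_lw)(x+i\eta),\qquad\varrho=|y|^2,$$
$$\chi_l=W_l-\sigma y_lW,\qquad B=\int_0^\infty\chi\chi^*\,e^{-\sigma\varrho-1/\sigma}\,\sigma^{d-3}\,d\sigma\ \ge0 .$$
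The automorphism $\rho_\theta(b)=e^{k\theta/2}be^{-k\theta/2}$ of $\mathbb H$ fixes $1$ and $k$, and rotates the $(i,j)$-plane. It acts on fields by $(\mathcal R_\theta B)(z)=\rho_\theta(B(\rho_{-\theta}z))$. Define
$$A=\frac1{2\pi}\int_0^{2\pi}\mathcal R_\theta B\,d\theta\ \ge0 .$$
The diagonal entries of $A$ are the rotational averages of those of $B$.

**Lemma 8.** The field $A$ is closed on $\{y\neq0\}$.

*Proof.* Let $a(\varrho)=\int_0^\infty e^{-\sigma\varrho-1/\sigma}\sigma^{d-3}d\sigma$. Integrating $\partial_\sigma(\sigma^{d-1}e^{-\sigma\varrho-1/\sigma})$, and then differentiating in $\varrho$, gives
$$\varrho a''+(d-1)a'=a,\qquad\varrho a'''+da''=a'.\tag{9}$$
Since $\bar y_n=-y_n$,
$$B_{ln}=aW_l\bar W_n+a'y_lW\bar W_n-a'W_l\bar Wy_n-a''y_l|W|^2y_n .$$

We apply $\bar{\mathcal D}_l=\partial_{x_l}-i\partial_{\eta_l}-j\partial_{\zeta_l}$ from the left and sum over $l$. We use
$$\bar{\mathcal D}_l\varrho=-2y_l,\qquad \bar{\mathcal D}_ly_l=2,\qquad iy_ni+jy_nj=0,\qquad jb=\bar bj\quad(b\in\mathbb C).$$
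Put $P=\sum\eta_lW_l$, $Q=\sum\zeta_lW_l$ and $Q_n=\sum\zeta_lW_{ln}$. By the Cauchy–Riemann and Helmholtz equations, the four terms give, in order,
$$\begin{aligned}
&-2a'(iP+jQ)\bar W_n-2aW\bar W_n,\\
&(2\varrho a''+2da')W\bar W_n+2a'(iP\bar W_n+jW\bar Q_n),\\
&2a''(iP+jQ)\bar Wy_n+2a'|W|^2y_n-2a'\operatorname{Re}(W\bar W_n),\\
&-(2\varrho a'''+2da'')|W|^2y_n-2a''(iP\bar W+jW\bar Q)y_n .
\end{aligned}$$
The terms containing $P$ cancel. By (9), what remains is
$$(\operatorname{div}B)_n=-2a'\big[j(Q\bar W_n-W\bar Q_n)-i\operatorname{Im}(W\bar W_n)\big]+2a''j(Q\bar W-W\bar Q)y_n .$$

The generator of $\mathcal R_\theta$ is the derivation $\mathcal R=\zeta\cdot\partial_\eta-\eta\cdot\partial_\zeta+\frac12[k,\cdot\,]$. It annihilates $k$, $y_n$ and $\varrho$, and
$$\mathcal R(W\bar W_n)=i(Q\bar W_n-W\bar Q_n)+j\operatorname{Im}(W\bar W_n),\qquad\mathcal R|W|^2=i(Q\bar W-W\bar Q).$$
As $ki=j$ and $kj=-i$, we obtain
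$$(\operatorname{div}B)_n=\mathcal R\big[2k(a''|W|^2y_n-a'W\bar W_n)\big].$$
This has rotational average zero. The operator $\operatorname{div}$ does not depend on the orthonormal basis of $\mathbb V$, so it commutes with $\mathcal R_\theta$. Hence $\operatorname{div}A=0$. ∎

### Size of the field

We have $B_{ll}\le2a|W_l|^2+2a''|y_l|^2|W|^2$, and
$$a\lesssim|y|^{1-2m},\quad a''\lesssim|y|^{-2m-2}\quad(|y|\le1),\qquad a+a''\lesssim e^{-2|y|}\quad(|y|\ge1).\tag{10}$$
For the first two bounds use $e^{-1/\sigma}\lesssim\min(1,\sigma^{1/2})$. For the last, rescale $\sigma$ by $|y|$.

Now take $w(x',t)=U(t)f(x')$ with $f$ Schwartz, and put
$$\mu_q=A_{dd}(\cdot,q),\qquad h=\langle\cdot\rangle^{-5m}*|f|^2 .$$
As a function of $x'$, $W$ is obtained from $f$ by the multiplier $\psi e^{it\omega-\eta\cdot\xi(\kappa)}$. Integrate its kernel by parts $5m$ times and apply Cauchy–Schwarz. The same works for $W_l$, so
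$$|W|^2+\sum_l|W_l|^2\lesssim\langle(t,y)\rangle^{10m}e^{2\min(|y|,\ |\tau|+\frac34|y'|)}h(x').$$
Combining this with (10) gives
$$\operatorname{tr}A\lesssim\langle q\rangle^Ch(x')\langle y'\rangle^{-5m}\big(1+|y|^{-2m}\big),\tag{11}$$
$$\mu_q\lesssim\langle q\rangle^Ch(x')\langle y'\rangle^{-5m}\big(1+|y|^{1-2m}+|\tau|^2|y|^{-2m-2}\big).\tag{12}$$
Here $|y|^2=|y'|^2+|\tau|^2$. In the same way, $A$ and all its derivatives decay rapidly in $z'$, locally uniformly in $q\notin\mathbb R$.

There is also a lower bound near the real points. Suppose $w_0=w(x_0,t_0)\ne0$. Then there is $\varepsilon>0$ such that, for $q$ close enough to $t_0$ and $r=|\tau|>0$,
$$\mu_q(x'+y')\ge c_d|w_0|^2r^{-2m}\qquad(|x'-x_0|\le\varepsilon,\ |y'|\le r).\tag{13}$$
Indeed, for $r^{-2}\le\sigma\le2r^{-2}$ we have $|\chi_d|\ge|w_0|/(2r)$, and the weight of this interval is $\gtrsim r^{-2(d-2)}$.

## 5. The main estimate

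**Proposition 9.** Let $f$ be Schwartz, $R\ge2$ and $1\le s\le R$. Assume $h(x')\le R\langle x'\rangle^{-5m}$. Put
$$\mu^*(x',y')=\sup_{|y''-y'|\le1/R}\mu_{is}(x'+y''),\qquad\mathcal N=\int_{\mathbb R^{2m}}\|\mu^*(\cdot,y')\|_{p/2}\,dy' .$$
Then
$$\int_{-R}^R\frac{\|U(t)f\|_p^p}{s+|t|}\,dt\lesssim_d1+\mathcal N^{p/2}\log R .$$

*Proof.* Let $C_0\ge1$, and then $C_1$, be large dimensional constants. Set
$$N=R^{C_1},\quad L=N^2,\quad\lambda=C_0NL^{-3},\quad\beta=N^m,\quad\mathbb T=\mathbb R^{3m}/(4L\mathbb Z)^{3m}.$$
A superscript "per" denotes periodization in $z'$. We consider $|q|\le4R$ with $\tau\ne0$.

**Step 1: admissibility.** By (12), $\mu_q(z')\le\prod_{l\le m}\nu(z_l)$, where
$$\nu(z_l)=R^C\langle x_l\rangle^{-5}\langle y_l\rangle^{-5}\Big(1+\varrho_l^{\frac1{2m}-1}+|\tau|^{\frac2m}\varrho_l^{-1-\frac1m}\Big),\qquad\varrho_l=|\tau|^2+|y_l|^2 .$$
We have $\int_{\mathbb R^3}\nu\le N$, uniformly as $\tau\to0$. So the mean $\bar\nu$ of $\nu^{\rm per}$ is at most $\lambda/2$. Solve $\Delta\phi=\nu^{\rm per}-\bar\nu$ on the three-dimensional torus. Then
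$$\det\Big(\lambda I+\mathsf H'\sum_l\phi(z_l)\Big)=\prod_l\big(\lambda-\bar\nu+\nu^{\rm per}(z_l)\big)\ge\mu_q^{\rm per}+(\lambda/2)^m .$$
Subtracting a large constant from $\sum\phi(z_l)$ gives a subsolution. Hence $F(q):=F(\mu_q^{\rm per})$ is defined.

By (11) and Lemma 7, $\Delta F\le\lambda N(1+|\tau|^{-1})$. Since $\Delta(|\tau|+|\tau|^2)=|\tau|^{-1}+4$, the function
$$\tilde F=F+1-\lambda N(|\tau|+|\tau|^2)$$
is superharmonic off the real axis. It satisfies $0\le F\le\tilde F\le F+1$.

**Step 2: the pole on the axis.** We claim that, for a dimensional constant $c_1>0$,
$$\liminf_{q\to t_0}\frac{F(q)}{\log(1/|\tau|)}\ge c_1\|U(t_0)f\|_p^p .\tag{14}$$

Fix $\theta\in(0,1]$, and take $x_0,w_0,\varepsilon,r$ as in (13). Regard $u=u[\theta\mu_q^{\rm per}]$ as a periodic function on $\mathbb V^m$. Fix a smooth $\phi_0(y')$ equal to $\log|y'|$ for $|y'|\ge1$. By (2), $\det\mathsf H'\phi_0=0$ there. Let $\gamma=c(\theta|w_0|^2)^{1/m}$ with $c$ small. On the cylinder $Z=\{|x'-x_0|\le\varepsilon,\ |y'|\le r^{1/2}\}$, put
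$$\bar u=\gamma\Big(\phi_0\Big(\frac{y'}r\Big)-\frac12\log\frac1r\Big)+r^{-1/2}\big(2|x'-x_0|^2+r-|y'|^2\big)+\frac\lambda4\big(r-|y'|^2\big).$$
For small $r$, we have $\bar u\ge0\ge u$ on $\partial Z$. Moreover,
$$\lambda I+\mathsf H'\bar u=\gamma r^{-2}(\mathsf H'\phi_0)(y'/r).$$
By (13) and the choice of $c$, this matrix has determinant at most $\theta\mu_q$ on $Z$. At an interior maximum of $u-\bar u$ we would have $0<D\le\lambda I+\mathsf H'\bar u$, and so $\det D\le\theta\mu_q$. This contradicts (6). Therefore $u\le\bar u$, and
$$-u(x_0+y')\ge\frac\gamma2\log\frac1r-O(1)\qquad(|y'|\le r).$$
Multiply by (13) and integrate over $|y'|\le r$. Now unfold (7) to $\mathbb V^m$ and apply Fatou's lemma in $(\theta,x_0)$. Since $p=2+2/m$, this proves (14).

**Step 3: comparison with a Newtonian potential.** Put
$$V(q)=\frac{c_1}2\int_{-R}^R\Big(\frac1{|q-t'|}-\frac1{3R}\Big)\|U(t')f\|_p^p\,dt' .$$
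This is harmonic off the axis and nonpositive on $|q|=4R$. Since $t'\mapsto\|U(t')f\|_p^p$ is continuous,
$$\limsup_{q\to t_0}\frac{V(q)}{\log(1/|\tau|)}\le c_1\|U(t_0)f\|_p^p .$$
For $\epsilon>0$, consider the superharmonic function $\tilde F-V+\epsilon\log(4R/|\tau|)$. It is nonnegative on the sphere, and by (14) it tends to $+\infty$ at the axis. The minimum principle, followed by $\epsilon\to0$, gives $V\le\tilde F$. At $q=is$ this reads
$$\int_{-R}^R\frac{\|U(t)f\|_p^p}{s+|t|}\,dt\lesssim F(is)+1 .\tag{15}$$

**Step 4: localizing the potential at $q=is$.** Write $\mu=\mu_{is}$ and $u=u[\mu^{\rm per}]$. Put $X=\int_{\mathbb T}(-u)\mu^{\rm per}$, so that $F(is)\le X$. By (12), $\mu\le N\langle z'\rangle^{-5m}$. The same bound holds for $\mu^{\rm per}$ on the cube $[-2L,2L]^{3m}$.

Take $0\le\vartheta\le1$ in $C_c^\infty(B_2)$ with $\vartheta=1$ on $B_1$. On the cube put
$$\underline u=-N\vartheta(z'/L)\langle z'\rangle^{-1}-m/N .$$
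By (2) and the choice of $C_0$, we have $\lambda I+\mathsf H'\underline u\ge(3N\langle z'\rangle^{-5}+\lambda/2)I$. Also $e^{\beta\underline u}\le2^{-m}$. So $\underline u$ is a subsolution, and $u\ge\underline u$.

It follows that $\tilde u=u+\lambda|z'|^2/6+(m+2)/N$ is positive on $\partial B_L$. Its Hessian is $D>0$. Let $v=\max(-\tilde u,0)$ on $B_L$, extended by zero. On the cube,
$$v\le-u\le v+C/N,\qquad v\lesssim N .$$
Since $\int\mu\lesssim N$ and $\int_{|z'|>L}\mu\lesssim NL^{-2m}$, we get
$$X\le C+\int v\mu .\tag{16}$$
Also $ve^{\beta u}\le1/\beta$ and $\lambda^m|B_L|\lesssim\beta$. So (6) gives
$$\int v\det D\le X+C .\tag{17}$$

**Step 5: a trace inequality.** We use Błocki's integration by parts [Bł]. Fix $y_0\in\mathbb R^{2m}$ and let $\phi=\log(R^{-2}+|y'-y_0|^2)$. By (2), $\mathsf H'\phi\ge0$ everywhere, and $\mathsf H'\phi\ge R^2I$ where $|y'-y_0|\le1/R$. The oscillation of $\phi$ on $B_L$ is $O(\log R)$, uniformly in $y_0$. Put
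$$I_n=\int v^{n+1}\det(\underbrace{\mathsf H'\phi,\dots,\mathsf H'\phi}_{n},\underbrace{D,\dots,D}_{m-n}).$$
For $n\ge1$, the function $v^{n+1}$ is $C^{1,1}$ with compact support in $B_L$, and $\mathsf H'v^{n+1}\ge-(n+1)v^nD$ almost everywhere. By Lemma 5 and (3),
$$I_n=\int\big(\phi-\max_{B_L}\phi\big)\det(\mathsf H'v^{n+1},\underbrace{\mathsf H'\phi,\dots,\mathsf H'\phi}_{n-1},D,\dots,D)\lesssim\log R\cdot I_{n-1}.$$
Iterating and using (17), we obtain
$$R^{2m}\int_{|y'-y_0|\le1/R}\int_{\mathbb R^m}v^d\,dx'dy'\le I_m\lesssim(\log R)^m(X+1).$$

Write $\int v\mu$ as the integral over $y_0$ of the average of $\int v\mu\,dx'$ over $|y'-y_0|\le1/R$. The exponents $d$ and $p/2$ are conjugate. So Hölder's inequality and (16) give
$$X+1\lesssim1+\mathcal N(\log R)^{m/d}(X+1)^{1/d}.$$
Hence $X\lesssim1+\mathcal N^{p/2}\log R$. Together with (15), this proves the proposition. ∎

## 6. Proofs of the analytic results

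### Proof of Theorem 2

First let $f$ be smooth and supported in $B_{CR}$, with $\|f\|_p=1$. Then $h\le R^{C'}\langle x'\rangle^{-5m}$. Apply Proposition 9 with $s=1$ and with $R^{C'}$ in place of $R$. By (12), $\mathcal N\lesssim\|h\|_{p/2}\lesssim1$, so the estimate holds. By density and translation, it holds for every $f\in L^p$ supported in a ball of radius $O(R)$.

For $|x'|\ge C|t|$, the kernel of $U(t)$ is $O_n(\langle x'\rangle^{-n})$ for every $n$. Tile $\mathbb R^m$ by cubes $Q$ of side $CR$. On $Q$, for $|t|\le R$,
$$|U(t)f|\le|U(t)(f1_{3Q})|+C\langle\cdot\rangle^{-d}*|f| .$$
Take $p$-th powers, integrate, and sum over $Q$. ∎

### Proof of Corollary 3

*The multiplier.* By a partition of unity and rotations, we may localize near the north pole. There the symbol has the form $b(\kappa,(\xi_d-\omega(\kappa))/\delta)$. Here $b$ lies in a bounded subset of $C_c^\infty$ and is supported in $|\kappa|\le1/4$. Inverting the Fourier transform in $\xi_d$ shows that the corresponding operator $S$ satisfies
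$$\|Sg(\cdot,t)\|_p\lesssim\int\delta\langle\delta t'\rangle^{-3}\,\|U(t')g(\cdot,t-t')\|_p\,dt' .$$
Apply Jensen's inequality and integrate in $t$. Theorem 2 with $R=2^n/\delta$, $n\ge0$, then gives $\|Sg\|_p^p\lesssim\log(1/\delta)\|g\|_p^p$.

*The extension operator.* As in Tao [Ta], we start the wave far away. It suffices to bound $\psi(D)U(t)\check G$ on $B_R$, where $G$ is supported in $|\kappa|\le1/4$ and $\|G\|_p=1$.

Let $f_0$ be $\check G$ smoothly cut off to $|x'|\lesssim R$, with a large implicit constant. By the kernel decay, replacing $\check G$ by $f_0$ changes the wave by $O(R^{-d})$ on $B_R$. Also $\|\hat f_0\|_p\lesssim1$ and $\|\partial^\alpha\hat f_0\|_\infty\lesssim R^{m+|\alpha|}$.

Put $f=U(-T)f_0$, where $T$ is a large fixed power of $R$. Stationary phase gives
$$|f(x')|\lesssim T^{-m/2}\big(|\psi\hat f_0|(\kappa_{x'})+R^CT^{-1}\big)\qquad(|x'|\le CT),$$
where $\nabla\omega(\kappa_{x'})=x'/T$. Elsewhere $|f(x')|\lesssim R^C|x'|^{-d}$. Hence $\|f\|_p^p\lesssim T^{m-mp/2}=T^{-1}$. By Theorem 2,
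$$\int_{-R}^R\|\psi(D)U(t)f_0\|_p^p\,dt=\int_{T-R}^{T+R}\|U(t)f\|_p^p\,dt\lesssim T\log T\,\|f\|_p^p\lesssim\log R .$$

*Sharpness.* Bessel asymptotics give $\|\mathcal E1\|_{L^p(B_R)}^p\asymp\log R$. For the multiplier, let $\hat g(\xi)=G((1-|\xi|)/\delta)$ with $G\in C_c^\infty$. The same asymptotics give
$$g=c\,\delta\Big(\int G\Big)\mathcal E1+O(\delta^2\langle x\rangle^{1-m/2})\qquad(|x|\le1/\delta),$$
and $|g|\lesssim\delta\langle x\rangle^{-m/2}\langle\delta x\rangle^{-1}$ everywhere. So $\|g\|_p\lesssim\delta$ if $\int G=0$, and $\|g\|_p\asymp\delta(\log\frac1\delta)^{1/p}$ otherwise. Choose $G$ with $\int G=0$ and $\int\Phi G\ne0$. ∎

### Proof of Theorem 4

After splitting into $O_d(1)$ pieces and rotating, we may assume $\xi_n=\xi(\kappa_n)$ with $|\kappa_n|\le1/4$. Fix $s\ge1$, and fix $\phi$ with $\hat\phi\in C_c^\infty(\mathbb R^m)$ and $\|\phi\|_p=1$. For large $T$, let $f_T(x')=\varphi(x',0)\phi(x'/T^2)$. Its wave is
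$$w_T(Z)=(2\pi)^{-m}\sum_nc_n\int e^{iZ\cdot\xi(\kappa_n+\kappa/T^2)}\hat\phi(\kappa)\,d\kappa,\qquad Z\in\mathbb C^d.\tag{18}$$
Proposition 9 applies with $R=T^{10m+1}$. We let $T\to\infty$ on both sides.

*The left side.* By (18),
$$U(t)f_T=\varphi(\cdot,t)\phi(\cdot/T^2)+o(T^{2m/p})\quad\text{in }L^p,$$
uniformly for $|t|\le T$. Consider the probability measure on $\mathbb R^m\times[-T,T]$ proportional to $|\phi(x'/T^2)|^p(s+|t|)^{-1}dx'dt$. Its integral of any fixed nonconstant character tends to $0$. Since $|\varphi|^p$ is a uniform limit of trigonometric polynomials,
$$\int_{-T}^T\frac{\|U(t)f_T\|_p^p}{s+|t|}\,dt=\big(2\,\mathrm M(|\varphi|^p)+o(1)\big)T^{2m}\log T .\tag{19}$$

*The right side.* Let $\mu^n_q(y')$ be the density associated with the plane wave $e^{i\xi_n\cdot x}$. The whole field of this wave is independent of $x$.

For fixed $x'$ and bounded $\eta$, (18) shows that $w_T$ and its first derivatives agree with those of $\phi(x')\varphi$ at $(T^2x'+i\eta',i\eta_d)$, up to $O(T^{-2})$. At each point, $\mu_q^{1/2}$ is a seminorm in $w$. Therefore
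$$\limsup_{T\to\infty}\mu^*(T^2x',y')\le|\phi(x')|^2\Big(\sum_n|c_n|\,\mu^n_{is}(y')^{1/2}\Big)^2 .$$
By (12), $\mu^*(T^2x',y')\le C_{s,\varphi}\langle x'\rangle^{-2m}\langle y'\rangle^{-5m}$. So the reverse Fatou lemma, (19) and Proposition 9 give
$$\mathrm M(|\varphi|^p)^{2/p}\le C_d\sum_{n,n'}|c_n||c_{n'}|\int(\mu^n_{is}\mu^{n'}_{is})^{1/2}\,dy' .\tag{20}$$

Finally let $s\to\infty$. By (10), the field of the $n$-th plane wave is $O(|y|^2e^{-2(|y|-|\xi_n\cdot y|)})$ for $|y|\ge1$. In particular, it decays exponentially in $y'$. Integrating (4) in $y'$ shows that
$$\int\mu^n_{is}\,dy'=\int\mu^n_i\,dy'\le C_d .$$
For $n\ne n'$, the vectors $\xi_n$ and $\xi_{n'}$ are not parallel. Hence $|\xi_n\cdot y|+|\xi_{n'}\cdot y|\le(2-c_\varphi)|y|$ for some $c_\varphi>0$. Since $|y|\ge s$, the off-diagonal terms of (20) tend to $0$. ∎

## 7. Proof of Theorem 1

### Parts (a) and (b)

We use the usual randomization argument [Wo]. Let $T$ range over $\delta$-tubes in a fixed ball with $\delta$-separated directions, and let $b_T\ge0$. Let $x_T$ be the centre of $\delta^{-2}T$. Let $g_T$ be $e^{-ix_T\cdot\xi}$ times the indicator of the $c\delta$-cap about the direction of $T$. Then $|\mathcal Eg_T|\gtrsim\delta^m$ on $\delta^{-2}T$.

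Apply Corollary 3 to $\sum\pm b_T^{1/2}g_T$ with $R\asymp\delta^{-2}$, and average over the signs. Since $mp=2d$, Khintchine's inequality gives
$$\int\Big(\sum_Tb_T1_T\Big)^{d/m}\lesssim\log\frac1\delta\ \sum_Tb_T^{d/m}|T| .$$
This is the dual form of the upper bound in (a), after the standard localization to unit cubes.

Testing that bound on $1_{K(\delta)}$ gives (b). Testing on the sets constructed in [FS] or [A] gives the lower bound in (a).

### Part (c)

Put $\delta_n=2^{-4^n}$ and $\gamma_n=4^n\Psi(4^n)^{-1/m}$. The integral converges exactly when $\sum\gamma_n<\infty$.

*Convergence.* Cover $K$ by small balls of radii $r_l$. Let $E_n$ be the union of the doubles of the balls with $\delta_{n+1}\le r_l<\delta_n$. Then $\sum_n\mathcal K_{\delta_{n+1}}1_{E_n}\ge1$ in every direction. By (a) and Hölder's inequality,
$$1\lesssim\sum_n4^{nm/d}|E_n|^{1/d}\le\Big(\sum_n\Psi(4^n)|E_n|\Big)^{1/d}\Big(\sum_n\gamma_n\Big)^{m/d}.$$
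Thus $\sum_lr_l^d\Psi(\log_2\frac1{r_l})\gtrsim_\Psi1$.

*Divergence.* By [A, §2], there is a map $x_*:[0,1]^m\to[0,1]^m$ such that
$$K_*=\{(x_*(v)+tv,t):v\in[0,1]^m,\ 0\le t\le1\}$$
satisfies $|K_*(\varepsilon)|\lesssim(\log\frac1\varepsilon)^{-m}$ for small $\varepsilon$.

Put $b_n=\min(1,\gamma_n)$, $S_n=b_1+\dots+b_n$ and $\ell_n=b_n/S_n$. By the Abel–Dini theorem, $\sum\ell_n=\infty$ and $\sum b_nS_n^{-d}<\infty$. Call $n$ *good* if $\ell_n\ge2^{-n}$. The sum of $\ell_n$ over good $n$ still diverges. So we can choose intervals $J_n=[t_n,t_n+\ell_n]\subset[0,1]$ such that the good ones cover every point of $[0,1]$ infinitely often.

Start with $x_0\equiv0$ on $[0,1)^m$. On each dyadic cube $v_Q+\delta_{n-1}[0,1)^m$, define
$$x_n(v)=x_{n-1}(v_Q)-t_n(v-v_Q)+\ell_n\delta_{n-1}\,x_*\Big(\frac{v-v_Q}{\delta_{n-1}}\Big).$$
The graph $\mathcal L_n=\{(x_n(v),v)\}$ lies within $O(\delta_{n-1})$ of $\mathcal L_{n-1}$. Hence $\mathcal L=\bigcap_{n_0}\overline{\bigcup_{n\ge n_0}\mathcal L_n}$ is compact and lies within $O(\delta_n)$ of each $\mathcal L_n$. Its projection to the $v$ variable is $[0,1]^m$. Let
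$$K=\{(x+tv,t):(x,v)\in\mathcal L,\ 0\le t\le1\}.$$

Over $J_n$, the lines of $\mathcal L_n$ lie in $\delta_{n-1}^{-m}$ affine images of $K_*$. Each of the affine maps has determinant $\ell_n^d\delta_{n-1}^m$, and its inverse has Lipschitz constant $O(1/(\ell_n\delta_{n-1}))$. For large good $n$, we have $\log(\ell_n\delta_{n-1}/\delta_n)\gtrsim4^n$. Therefore $K\cap\{t\in J_n\}$ is covered by $O(\delta_n^{-d}\ell_n^d4^{-nm})$ sets of diameter $\delta_n$. The cost of this cover is
$$O\big(\ell_n^d4^{-nm}\Psi(4^n)\big)=O(\ell_n^d\gamma_n^{-m})=O(b_nS_n^{-d}).$$
These costs are summable, and every tail of the sequence of good covers contains $K$. So $K$ has measure zero for the gauge. Finitely many rotated copies of $K$ form a Kakeya set. ∎
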